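\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{{\rm d}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\sC}{\mathsf C}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Generalised hydrodynamics of the integrable Boussinesq equation\\ beyond the soliton gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bonnemain and Doyon constructed, heuristically, the generalised hydrodynamics of a gas of solitons of the ``good'' Boussinesq equation. We prove the Euler-scale part of this theory and remove its restriction to solitons. We consider all Schwartz data in the range of the Miura map whose energy is at most proportional to the macroscopic length. They may contain a dense soliton gas together with radiation, and we assume no smallness, randomness or local equilibrium. If the local Lyapunov exponents of the Lax operator converge at time zero, they converge at all macroscopic times. The limit is uniquely determined by the initial densities of states, obeys a closed bidirectional kinetic equation, and gives the weak limit of the field. For $N$-soliton solutions we recover the equations of Bonnemain and Doyon at every density. The Lax operator is of third order and not self-adjoint, so the proof relies on invariant complex cones and a comparison principle for subharmonic functions.
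\end{abstract}

\tableofcontents

\section{Introduction}

An integrable wave equation observed on large scales is expected to behave as a fluid of quasi-particles. This idea goes back to the soliton gases of Zakharov \cite{Zak} and El \cite{El}, and has become part of generalised hydrodynamics (GHD) \cite{CDY,BCDF}. The state of the fluid is a density of states (DOS). It is transported at an effective velocity, which depends on the DOS through the two-body scattering shift.

Bonnemain and Doyon \cite{BD} developed this theory for the ``good'' Boussinesq equation
\begin{equation}\label{bou}
u_{tt}-u_{xx}=-6(u^2)_{xx}-u_{xxxx}\;.
\end{equation}
They obtained two coupled kinetic equations, for right- and left-moving solitons, of the form proposed in \cite{CER}. Their work has since been carried over to the Kadomtsev--Petviashvili (KP) equation \cite{BBDRE,BBDER}. It leaves two questions open. The first is to derive the kinetic equations from \eqref{bou}, since local equilibrium and the quasi-particle picture are assumed in \cite{BD}. The second, raised in the conclusion of \cite{BD}, concerns radiation, which a generic field contains and the construction ignores.

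Derivations of GHD from a microscopic dynamics are few. They exist for hard rods \cite{BDS} and for the box-ball system \cite{CS}. Aggarwal and Nicoletti \cite{AN} recently treated the Toda lattice with independent initial variables at small positive density, by proving that the eigenvectors of its symmetric Lax matrix remain localised. For the Korteweg--de Vries (KdV) equation, Doyon \cite{Doy} has rigorously located the solitons within a gas, leaving the proof of the kinetic equation to future work. The Lax--Levermore theory \cite{LL}, lately extended to general profiles \cite{Airy}, concerns slowly varying KdV data. The coupling of solitons to radiation has been studied for the Toda chain in \cite{Bro}, at a physical level of rigour. We know of no derivation of GHD for \eqref{bou}, or for another wave equation with a third-order Lax operator.

This paper answers both questions for a large class of solutions. We only require that the Lax operator, shifted by a constant, be a product of real first-order operators, and that the energy be extensive. Theorem~\ref{thm} shows that the Euler-scale limit then exists at all times as soon as it exists initially, and that it obeys GHD. Solitons and radiation appear as different parts of the spectrum of the same two densities of states. Corollary~\ref{cor} recovers the equations of \cite{BD}.

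We do not follow individual quasi-particles. Instead we compare two arbitrary points of space-time through the transfer matrix that joins them, whose logarithmic norm is subharmonic in the spectral parameter. This yields a \emph{two-point condition} on every limit, and we show that the condition determines the limit. Several ingredients are borrowed. The relation between Lyapunov exponents, the DOS and subharmonicity comes from the theory of ergodic operators \cite{JM,CrS}, and the generating conservation law from modulation theory \cite{FFM}. Height functions were used to solve the GHD equation in \cite{DSY,HD}, and potential theory was applied to soliton gases in \cite{KT}. Complex cones as a substitute for positivity appear in \cite{Rugh}, and the reduction of the Boussinesq spectral problem to second order in \cite{McK}. What we add is a cone adapted to the Boussinesq Lax pair, the two-point condition, and the comparison principle.

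Section~\ref{sec:eq} describes the class of solutions. Section~\ref{sec:dos} constructs the densities of states and proves the two-point condition. Section~\ref{sec:ghd} states and proves the hydrodynamic limit, and specialises it to the soliton gas. Section~\ref{sec:concl} concludes. Two appendices contain the energy estimate and a lemma of potential theory.

\section{The Boussinesq equation and its modified form}\label{sec:eq}

\subsection{The Miura map}

We write \eqref{bou} as the system
\begin{equation}\label{sys}
u_t=w_x\;,\qquad w_t=(u-6u^2-u_{xx})_x\;,
\end{equation}
so that our $w$ is the $w_x$ of \cite{BD}. It is equivalent to $L_t=\sqrt3\,[\partial_x^2+2u,L]$, where
\[
L=\partial_x^3+\big(3u-\tfrac14\big)\partial_x+\tfrac32u_x+\tfrac{\sqrt3}{2}w\;.
\]
Fix $\lambda_*$ such that $k^3-k/4=\lambda_*$ has three real roots $\kappa_1<\kappa_2<\kappa_3$. The Miura map \cite{FG,CL} is defined by
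\begin{equation}\label{fact}
L-\lambda_*=(\partial_x-m_3)(\partial_x-m_2)(\partial_x-m_1)\;,\qquad m_1+m_2+m_3=0\;,
\end{equation}
with real $m_j$. It sends solutions of the modified equation
\begin{equation}\label{mod}
\partial_tm_j=\sqrt3\,\partial_xb_j\;,\qquad b_j=\tfrac13(m_{j+2}-m_{j+1})_x+m_j^2-\tfrac13|m|^2
\end{equation}
to solutions of \eqref{sys}. Indices are taken modulo 3. In terms of $Q=\alpha+i\beta=\frac12(m_3-m_1)+\frac{i\sqrt3}{2}m_2$, equation \eqref{mod} reads $iQ_t=Q_{xx}+(\bar Q^2)_x$, and \eqref{fact} reads
\begin{equation}\label{miura}
u=\tfrac1{12}+\tfrac23\alpha_x-\tfrac13|Q|^2\;,\qquad
w=\tfrac23\Big[\beta_{xx}-\beta\alpha_x-3\alpha\beta_x+\tfrac23\Im(Q^3-Q_\infty^3)\Big]\;.
\end{equation}
Here $Q_\infty$ is the value of $Q$ in the vacuum $m=\kappa$, and $|m|^2=2|Q|^2$. We say that a solution of \eqref{sys} is \emph{of Miura type} if it arises in this way with $r=Q-Q_\infty$ in the Schwartz class.

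\subsection{Energy and Euler scaling}

The size of a solution is measured by
\[
\E=\int_\R\dd x\,\big(|r_{xx}|^2+|r|^2|r_x|^2+|r|^6+|r|^2\big)\;.
\]

\begin{proposition}\label{energy}
Every Schwartz datum $r(\cdot,0)$ generates a unique global Schwartz solution of \eqref{mod}. It satisfies $\E(t)\le C\E(t')$ for all $t,t'$, with $C$ depending only on $\kappa$.
\end{proposition}

The proof is in Appendix~\ref{app:A}. From now on we consider a family of solutions of Miura type with fixed $\kappa$, indexed by $\ve\to0$. Macroscopic points are denoted by $P=(X,T)=(\ve x,\ve t)$. Our first assumption is that the energy is extensive:
\begin{equation}\tag{A1}
\sup_\ve\ \ve\,\E(0)<\infty\;.
\end{equation}
The data may otherwise oscillate arbitrarily on the microscopic scale. We shall use the averaged norms $\|F\|_s=\sup_a\big(\ve\int_a^{a+1/\ve}|F|^s\dd x\big)^{1/s}$. By (A1) and Proposition~\ref{energy},
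\begin{equation}\label{apriori}
\|m\|_4+\|m_x\|_2+\|b\|_2\le C\;,\qquad \ve\int_\R\dd x\,\big(u^2+|u|^3+w^2\big)\le C\;,
\end{equation}
uniformly in $t$ and $\ve$. For $|u|^3$ we used $\int|r_x|^3\le2\int|r||r_x||r_{xx}|$.

\subsection{Soliton solutions}\label{sec:sol}

A soliton has an amplitude parameter $\eta$ and a velocity $v=\pm\sqrt{1-\eta^2}$. Set
\[
p=\frac\eta2-\frac{v}{2\sqrt3}\;,\qquad q=-\frac\eta2-\frac{v}{2\sqrt3}\;,
\]
so that $p^3-p/4=q^3-q/4$. For distinct solitons, the $N$-soliton solution is $u=(\log\tau)_{xx}$ with
\[
\tau=\sum_{J\subset\{1,\dots,N\}}\exp\Big(\sum_{i\in J}\xi_i+\sum_{i<j\in J}\varphi_{ij}\Big)\;,\qquad
e^{\varphi_{ij}}=\frac{(p_i-p_j)(q_i-q_j)}{(p_i-q_j)(q_i-p_j)}\;,
\]
and $\xi_i=\eta_i(x-v_it-x_i^0)$. The shift $\varphi_{ij}$ is the $\varphi_{\rm O}$ of \cite{BD} for an overtaking collision and their $\varphi_{\rm H}$ for a head-on one. We assume that right- and left-movers have $\eta\le\eta_+$ and $\eta\le\eta_-$ respectively, where
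\begin{equation}\label{reg}
\arcsin\eta_++\arcsin\eta_-<\pi/3\;.
\end{equation}
This is the regularity condition of \cite[Sec.~2.5]{BD} in which all amplitudes are below $\sqrt3/2$. Let $K_\pm$ be the interval $[q,p]$ of the soliton with amplitude $\eta_\pm$ and direction $\pm$. It contains the intervals of all smaller solitons with that direction. Condition \eqref{reg} allows us to choose $\lambda_*$ so that $K_+\subset(\kappa_1,\kappa_2)$ and $K_-\subset(\kappa_2,\kappa_3)$.

Let $\tau^{[k]}$ be obtained from $\tau$ by multiplying each $e^{\xi_i}$ by $(k-p_i)/(k-q_i)$, and $\tau^{[k,k']}$ by doing so twice. We recall two standard facts \cite{Dic}. The function
\[
\Psi(k)=e^{\Xi(k)}\,\tau^{[k]}/\tau\;,\qquad \Xi(k)=kx+\sqrt3\big(k^2-\tfrac16\big)t\;,
\]
solves $L\Psi=(k^3-k/4)\Psi$ and $\Psi_t=\sqrt3(\Psi_{xx}+2u\Psi-\Psi/6)$. Its Wronskians are
\begin{equation}\label{fay}
{\rm Wr}\big(\Psi(k),\Psi(k')\big)=(k'-k)\,e^{\Xi(k)+\Xi(k')}\,\tau^{[k,k']}/\tau\;.
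\end{equation}
At $k=\kappa_j$ all the factors $(k-p_i)/(k-q_i)$ are positive. Hence $m_1=\partial_x\log\Psi(\kappa_1)$ and $m_3=-\partial_x\log{\rm Wr}(\Psi(\kappa_1),\Psi(\kappa_2))$ are smooth. They give \eqref{fact} and \eqref{mod}, so the solution is of Miura type.

For one soliton these factors stay in a compact subset of $(0,\infty)$, so $r$, $r_x$ and $r_{xx}$ are $O(\eta e^{-|\xi|})$ and $\E\le C$. As $t\to\infty$ the $N$ solitons separate, and Proposition~\ref{energy} gives $\E(0)\le CN$. Thus (A1) holds with $\ve=1/N$, whatever the positions $x_i^0$.

\section{Densities of states}\label{sec:dos}

\subsection{Jost solutions and invariant cones}

Equation \eqref{mod} is the compatibility condition of the traceless system
\begin{equation}\label{lax}
\partial_x\psi_j=m_j\psi_j+z\psi_{j+1}\;,\qquad
\partial_t\psi_j=\sqrt3\,\big(b_j\psi_j-zm_{j+2}\psi_{j+1}+z^2\psi_{j+2}\big)\;.
\end{equation}
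Its first component solves $L\psi_1=(\lambda_*+\mu)\psi_1$ with $\mu=z^3$. Changing the cube root $z$ conjugates \eqref{lax} by a diagonal unitary matrix, so all norms below depend only on $\mu$. Solutions $\phi$ of the adjoint system satisfy $\partial_x\phi_j=-m_j\phi_j-z\phi_{j-1}$ and keep the bilinear product $\phi\cdot\psi$ constant. We work on the two slit planes
\[
\Omega_+=\C\setminus(-\infty,0]\;,\qquad\Omega_-=\C\setminus[0,\infty)\;,
\]
with $z=z_\pm=\pm(\pm\mu)^{1/3}$ on $\Omega_\pm$.

The vacuum exponents are the roots $k$ of $\prod_j(k-\kappa_j)=\mu$. Two of them satisfy $k^2+kk'+k'^2=1/4$, so they can share their real part only if $\mu$ is real. For non-real $\mu$ we label them so that $\Re k_+>\Re k_0>\Re k_-$. The root $k_\pm$ extends analytically to $\Omega_\pm$, where its real part remains strictly extremal. The usual Volterra equations therefore define Jost solutions $\psi^\pm$ of \eqref{lax} and $\phi^\pm$ of the adjoint system, analytic on $\Omega_\pm$, with
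\[
\psi^\pm\sim e^{k_\pm x}\quad(x\to\mp\infty)\;,\qquad\phi^\pm\sim e^{-k_\pm x}\quad(x\to\pm\infty)\;,
\]
up to multiplication by vacuum eigenvectors. For non-real $\mu$, evaluation at $x\to\pm\infty$ gives $\phi^\pm\cdot\psi^\mp=0$.

We need control of these solutions that survives as $\ve\to0$. We write $A\doteq B$ when $|\log(A/B)|\le C\ve^{-1/2}$, with $C$ independent of $\ve,x,t$ and locally uniform in $\mu$. We also set $\Sigma\psi=\psi_1+\psi_2+\psi_3$.

\begin{lemma}\label{cone}
For $\mu\in\Omega_\pm$ we have $|\Sigma\psi^\pm|\ge\frac12\sum_j|\psi_j^\pm|$, and
\begin{equation}\label{ratio}
|\psi^\pm_j|\doteq|\psi^\pm|\;,\qquad|\phi_j^\pm|\doteq|\phi^\pm|\;,\qquad|\phi^\pm\cdot\psi^\pm|\doteq|\phi^\pm|\,|\psi^\pm|\;.
\end{equation}
\end{lemma}

\begin{proof}
The map $(x,m,z)\to(-x,-m,-z)$ exchanges the two signs. Reversing $x$ and the order of the indices turns the adjoint equation into the direct one. Together with complex conjugation, this reduces the discussion to $\psi^+$ and $\theta=\arg\mu\in[0,\pi)$.

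For $\theta>0$, let $\mathcal C$ be the open cone of vectors with non-zero components such that each $\zeta_j=z\psi_{j+1}/\psi_j$ has argument $\vartheta_j\in(0,\theta)$. Since $\zeta_1\zeta_2\zeta_3=\mu$, we then have $\sum_j\vartheta_j=\theta$.

We claim that $\mathcal C$ is preserved as $x$ increases. Suppose that a solution first leaves it at $x_0$. If $\psi_j$ had a zero of order $n$ there, then $\zeta_j=\partial_x\log\psi_j-m_j\sim n/(x-x_0)$. This would force $\vartheta_j\to\pi$, contradicting $\vartheta_j<\theta$. So the $\zeta_j$ are bounded near $x_0$. Because $m$ is real,
\[
\partial_x\vartheta_j=\Im\zeta_{j+1}-\Im\zeta_j\ge-|\zeta_j|\,\vartheta_j\;.
\]
All the $\vartheta_j$ therefore remain positive at $x_0$. Their sum is $\theta$, so the solution is still in $\mathcal C$, which proves the claim. For $\theta=0$ we let $\mathcal C$ consist of the multiples of positive vectors, and invariance is clear.

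The vacuum eigenvector has $\zeta_j=k_+-\kappa_j$. For $\theta>0$ these numbers lie in the upper half-plane, and by continuity from $\mu>0$ their arguments add up to $\theta$. This vector is thus in $\mathcal C$, and so is $\psi^+$ for every $x$.

In $\mathcal C$ the three differences $\arg(\psi_{j+1}/\psi_j)=\vartheta_j-\theta/3$ add up to zero and have modulus below $2\pi/3$. The components therefore lie in a sector of opening $2\pi/3$, which gives the bound on $\Sigma\psi^+$. Likewise, the arguments $\vartheta_j^*$ of $z\phi^+_{j-1}/\phi^+_j$ lie in $[0,\theta]$ and add up to $\theta$. Consecutive products $\phi_j^+\psi_j$ differ in argument by $\vartheta_j-\vartheta^*_{j+1}$, so all three lie in a sector of opening $\theta$. Hence
\begin{equation}\label{pair}
|\phi^+\cdot\psi|\ge\cos(\theta/2)\sum_j|\phi_j^+\psi_j|\qquad\text{for all }\psi\in\mathcal C\;.
\end{equation}

It remains to compare components. Let $(\sC\psi)_j=\psi_{j+1}$. At $\mu=1$, the entries of the propagator from $x-1$ to $x$ lie between $e^{-I}$ and $e^{I}$ times the positive entries of $e^{\sC}$, where $I=\int_{x-1}^x|m|\le C\ve^{-1/2}$. Hence $\psi^+_{j+1}/\psi^+_j\doteq1$ at $\mu=1$. The function $\log(\psi^+_{j+1}/\psi_j^+)$ is analytic on $\Omega_+$ with imaginary part bounded by $\pi$. By the Schwarz lemma it differs from its value at $\mu=1$ by a locally bounded amount. This proves the first two relations in \eqref{ratio}, and \eqref{pair} gives the third.
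\end{proof}

\subsection{Height functions}

We define the height functions
\begin{equation}\label{height}
S^\ve_\pm(P;\mu)=\ve\log\frac{\Sigma\psi^\pm(P/\ve;\mu)}{\Sigma\psi^\pm(0;\mu)}\;,\qquad\mu\in\Omega_\pm\;,
\end{equation}
with the logarithm continuous in $P$ and zero at the origin. Let $n=\psi^\pm/\Sigma\psi^\pm$ and $y=n-\frac13(1,1,1)$. By Lemma~\ref{cone}, $n$ and $y$ are bounded by an absolute constant. From \eqref{lax},
\begin{equation}\label{grad}
\partial_XS_\pm^\ve=z+m\cdot y\;,\qquad\partial_TS_\pm^\ve=\sqrt3\,\big(z^2+b\cdot y-z\,\sC m\cdot y\big)\;.
\end{equation}

To integrate such identities we join two points by a horizontal, a vertical and a horizontal segment. By Fubini's theorem, the vertical one can be placed, within a distance $|P-P'|$ of the points, where the integrand is no larger than its average. With \eqref{apriori} this gives
\begin{equation}\label{holder}
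|S_\pm^\ve(P;\mu)-S^\ve_\pm(P';\mu)|\le C\big(1+|\mu|^{2/3}\big)|P-P'|^{1/2}\qquad\text{for }|P-P'|\le1\;.
\end{equation}
By the Arzel\`a--Ascoli and Montel theorems, every sequence $\ve\to0$ has a subsequence along which $S^\ve_\pm$ converges locally uniformly on $\R^2\times\Omega_\pm$. We call any such limit $S=(S_+,S_-)$ a \emph{limit point}.

\begin{lemma}\label{large}
For $|\mu|\ge1$ and $|\arg(\pm\mu)|\le3\pi/4$, uniformly in $t$ and $\ve$,
\[
\Big\|\partial_XS_\pm^\ve-z-\frac{|m|^2}{6z}\Big\|_1\le\frac{C}{|z|^2}\;,\qquad
\big\|\partial_TS^\ve_\pm-\sqrt3z^2\big\|_1\le\frac{C}{|z|}\;.
\]
\end{lemma}

\begin{proof}
The vector $y$ lies in the plane $\Sigma y=0$ and solves $y_x=z(\sC-1)y+F$, with $F_j=(m_j-m\cdot y)n_j$. Thus $|F|\le C|m|$ and $|F-m/3|\le C|m||y|$. On that plane $z(\sC-1)$ is normal, with eigenvalues $\sqrt3ze^{\pm5\pi i/6}$. In the given sector their real parts have one sign and are comparable to $|z|$. A bounded solution is therefore the convolution of its source with a kernel of mass $O(1/|z|)$, and $\|y\|_4\le C/|z|$.

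Put $y_0=(2+\sC)m/(9z)$, so that $z(1-\sC)y_0=m/3$. Then $y-y_0$ solves the same equation with source $F-m/3-\partial_xy_0$. By \eqref{apriori} this source has $\|\cdot\|_2$-norm $O(1/|z|)$, so $\|y-y_0\|_2\le C/|z|^2$. Finally $m\cdot\sC m=-|m|^2/2$ gives $m\cdot y_0=|m|^2/(6z)$ and $\sC m\cdot y_0=0$. Substitution in \eqref{grad} concludes the proof.
\end{proof}

In particular every limit point satisfies
\begin{equation}\label{asym}
S_\pm(P;\mu)=z_\pm X+\sqrt3z_\pm^2T+o(1)\qquad\text{as }\mu\to i\infty\;.
\end{equation}

\subsection{The two-point condition}

By a \emph{pair} we mean functions $D=(D_+,D_-)$, analytic on $\Omega_+$ and $\Omega_-$ respectively, real on the real axis and bounded by $C(1+|\mu|^{2/3})$. Off the real axis we set $D_0=-D_+-D_-$ and define the two \emph{gaps}
\begin{equation}\label{gaps}
Y_-[D]=\Re(D_+-D_0)=\Re(2D_++D_-)\;,\qquad Y_+[D]=\Re(D_0-D_-)=-\Re(D_++2D_-)\;.
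\end{equation}
A pair is \emph{admissible} if $|Y_\pm[D]|$ is subharmonic on $\Omega_\pm$ for both signs. Here and below, subharmonic means almost everywhere equal to a subharmonic function. Values on the real axis are limits of averages over small discs. Admissibility is preserved by real multiples and by $L^1_{\rm loc}$ limits of pairs.

Let $\M$ be the transfer matrix of \eqref{lax} from $P'/\ve$ to $P/\ve$. It is entire in $z$, and $\det\M=1$.

\begin{proposition}\label{two}
Let $S$ be a limit point and $D=S(P)-S(P')$. Then $D$ is admissible. If moreover $T=T'$ and $X>X'$, then both gaps of $D$ are non-negative, and along the subsequence
\begin{equation}\label{lyap}
\ve\log\|\M^{\pm1}\|\to\pm\Re D_\pm\qquad\text{on }\Omega_\pm\;.
\end{equation}
\end{proposition}

\begin{proof}
The projectors $\Pi^\pm=\psi^\pm\otimes\phi^\pm/(\phi^\pm\cdot\psi^\pm)$ are analytic on $\Omega_\pm$, and $\|\Pi^\pm\|\doteq1$ by \eqref{ratio}. For non-real $\mu$ they annihilate each other. Then $\Pi^0=1-\Pi^+-\Pi^-$ is a third projector of rank one, also with $\|\Pi^0\|\doteq1$. All three are intertwined by $\M$.

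Let $e_a$ be unit vectors spanning their ranges. The inverse of the matrix $(e_+,e_0,e_-)$ has rows of length $\|\Pi^a\|$, so at every point
\begin{equation}\label{det}
|\det(e_+,e_0,e_-)|\doteq1\;.
\end{equation}
Now take the $e_a$ and $\Pi^a$ at $P'/\ve$. Since $\det\M=1$, \eqref{det} gives $\prod_a|\M e_a|\doteq1$. By \eqref{height} and Lemma~\ref{cone}, $\ve\log|\M e_a|\to\Re D_a$ for $a=\pm$, and hence also for $a=0$. Therefore, off the real axis,
\[
\ve\log\|\M(1-\Pi^-)\|\to\max(\Re D_+,\Re D_0)=\tfrac12\big|Y_-[D]\big|-\tfrac12\Re D_-\;.
\]
The left-hand side is subharmonic on all of $\Omega_-$. It is locally uniformly bounded above there, because Gronwall's inequality along a three-segment path gives $\ve\log\|\M\|\le C(1+|z|^2)$. An almost everywhere finite limit of such functions is subharmonic \cite[Thm.~4.1.9]{Hor}. Since $\Re D_-$ is harmonic on $\Omega_-$, it follows that $|Y_-[D]|$ is subharmonic there. The matrix $\M(1-\Pi^+)$ gives the same conclusion for $Y_+$.

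Let now $T=T'$ and $X>X'$, and write $x,x'$ for the microscopic positions. A solution $\psi$ which starts in $\mathcal C$ at $x'$ stays in $\mathcal C$. By \eqref{pair}, \eqref{ratio} and the conservation of $\phi^+\cdot\psi$,
\[
\frac{|\psi(x)|}{|\psi(x')|}\le e^{C\ve^{-1/2}}\,\frac{|\phi^+(x')|}{|\phi^+(x)|}\doteq|\M e_+|\;.
\]
The cone contains a basis of $\C^3$ independent of $\ve$, so $\ve\log\|\M\|\to\Re D_+$. Symmetrically $\ve\log\|\M^{-1}\|\to-\Re D_-$. This proves \eqref{lyap}, and shows that $\Re D_+\ge\Re D_0\ge\Re D_-$.
\end{proof}

We abbreviate $Y_\pm(P)=Y_\pm[S(P)]$ and define
\begin{equation}\label{dos}
g_\pm=\partial_XY_\pm\;,\qquad h_\pm=-\partial_TY_\pm\;,\qquad\rho_\pm=\frac{\Delta g_\pm}{4\pi}\;,\qquad f_\pm=\frac{\Delta h_\pm}{4\pi}\;.
\end{equation}
Here $\Delta$ is the Laplacian in $\mu\in\Omega_\pm$, so $\rho_\pm$ and $f_\pm$ are carried by the half-line $\pm\mu>0$.

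By \eqref{lyap}, $\Re\partial_XS_+$ is the top local Lyapunov exponent. By \eqref{gaps}, $2\pi\rho_-$ is its Laplacian, as in the Thouless formula. We accordingly call $\rho_-$ and $\rho_+$ the left and right densities of states, and $f_\pm$ their fluxes. The Lyapunov gap $g_\pm$ will play the role of the density of available space.

\section{Generalised hydrodynamics}\label{sec:ghd}

\subsection{Euler hydrodynamics}

Our second assumption says only that the initial data have a macroscopic profile:
\begin{equation}\tag{A2}
\text{at }T=T'=0,\quad\lim_{\ve\to0}\ve\log\|\M^{\pm1}\|\ \text{ exists for all }X>X'\text{ and }\pm\mu>0\;.
\end{equation}
By \eqref{lyap} and analytic continuation, (A2) holds exactly when all limit points agree at $T=0$. Under (A1) it therefore always holds along a subsequence.

\begin{theorem}\label{thm}
Consider solutions of the Boussinesq equation of Miura type which satisfy {\rm(A1)} and {\rm(A2)}.
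\begin{enumerate}
\item The height functions converge locally uniformly on $\R^2\times\Omega_\pm$. For each $P$, the limit $S(P)$ is the only pair with the behaviour \eqref{asym} such that $S(P)-S(X',0)$ is admissible for every $X'\in\R$. It depends on the data only through the initial densities of states.
\item For almost every $P$, $g_\pm$ is a non-negative function, $\rho_\pm$ a non-negative measure and $f_\pm$ a signed measure. They obey
\begin{equation}\label{ghd}
\partial_T\rho_\pm+\partial_Xf_\pm=0\;,\qquad g_\pm f_\pm=h_\pm\rho_\pm\;,\qquad h_\pm=0\ \text{ wherever }g_\pm=0\;,
\end{equation}
the first equation holding in the sense of distributions. The system is closed: $g_\pm$, $h_\pm$ and $f_\pm$ at $P$ are uniquely determined by $\rho_+$ and $\rho_-$ at $P$.
\item The fields $u$, $w$ and $u^2$ converge as distributions in $(X,T)$. The limit of $u$ is
\begin{equation}\label{ubar}
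\bar u=\tfrac1{12}-\lim_{\mu\to+\infty}z_+\big(\partial_XS_+-z_+\big)\;.
\end{equation}
The other two limits are fixed by $\partial_T\bar u=\partial_X\bar w$ and $\partial_T\bar w=\partial_X(\bar u-6\overline{u^2})$, together with $\bar w\in L^\infty_TL^2_X$ and $\overline{u^2}\in L_T^\infty L_X^{3/2}$.
\end{enumerate}
\end{theorem}

Where $g_\pm>0$, \eqref{ghd} gives $f_\pm=v_\pm^{\rm eff}\rho_\pm$ with $v^{\rm eff}_\pm=h_\pm/g_\pm$, which is the usual GHD equation. Where $g_\pm=0$ the gas is condensed, and $h_\pm=0$ takes over. The next three subsections prove the three parts in turn.

\subsection{The comparison principle}

In GHD the occupation function is constant along characteristics, so the state at $P$ is tied to the initial line. The next statement makes this precise without using characteristics. We write $F\vee0$ for $\max(F,0)$.

\begin{proposition}\label{comp}
Let $(G^X)_{X\in\R}$ be pairs whose differences are admissible. Suppose that each of their two gaps is non-decreasing in $X$, is continuous in $X$ with values in $L^1_{\rm loc}$, and tends to $\pm\infty$ as $X\to\pm\infty$ at every non-real $\mu$. Let $A$ and $B$ be pairs such that $A-G^X$ and $B-G^X$ are admissible for all $X$, and $A-B\to0$ as $\mu\to i\infty$. Then $A=B$.
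\end{proposition}

\begin{proof}
We first show that $A-B$ is admissible. Fix a sign, and let $a,b,c_X$ be the corresponding gaps of $A,B,G^X$. By Lemma~\ref{kato} of Appendix~\ref{app:B}, the differences $a-c_X$ and $b-c_X$ are in $H^1_{\rm loc}$, and their positive and negative parts are subharmonic. Put $W=a-b$ and fix $\delta>0$. Let $\chi\ge0$ be a bounded $H^1$ function with compact support $K$ in the slit plane, vanishing where $W\le\delta$.

By the sub-mean inequality, non-negative subharmonic functions which tend to zero in $L^1_{\rm loc}$ do so uniformly on $K$. This applies to $(a-c_X)\vee0$ as $X\to+\infty$, and to $(c_X-b)\vee0$ as $X\to-\infty$. It also applies to $c_X-c_{X'}$ for small $X-X'>0$. We can therefore find $X_0<\dots<X_n$ such that, with $c_i=c_{X_i}$, almost everywhere on $K$
\[
c_0\le b+\delta/4\;,\qquad c_n\ge a-\delta/4\;,\qquad0\le c_{i+1}-c_i\le\delta/4\;.
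\]
Let $\omega_i=\min(a-c_i,c_i-b)\vee0$. Where $W>\delta$ on $K$, some $c_i$ is within $\delta/4$ of $(a+b)/2$, so $\sum_i\omega_i\ge\delta/4$. Hence the functions
\[
\chi_i=\frac{\chi\,\omega_i}{\max(\sum_l\omega_l,\ \delta/4)}
\]
are non-negative, belong to $H^1$, and add up to $\chi$.

The function $\chi_i$ vanishes outside the set $\{b<c_i<a\}$. On that set $W$ coincides with the subharmonic function $|a-c_i|+|c_i-b|$. Since $H^1$ functions have equal gradients almost everywhere on the set where they agree,
\[
\int\nabla W\cdot\nabla\chi=\sum_i\int\nabla\big(|a-c_i|+|c_i-b|\big)\cdot\nabla\chi_i\le0\;.
\]
By Lemma~\ref{kato}, $W\vee0$ is subharmonic. Exchanging $a$ and $b$ shows that $|W|$ is subharmonic. So $D=A-B$ is admissible.

Now let $\Phi=\max(\Re D_+,\Re D_0,\Re D_-)$, which is non-negative because the three terms add up to zero. On $\Omega_-$ it is the maximum of $\frac12|Y_-[D]|-\frac12\Re D_-$ and $\Re D_-$, hence subharmonic. The same holds on $\Omega_+$. It is bounded near $\mu=0$, so it is subharmonic on $\C$.

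Moreover $\Phi$ is $O(|\mu|^{2/3})$ at infinity and tends to zero along the imaginary axis. The Phragm\'en--Lindel\"of principle in the half-planes $\pm\Re\mu>0$ shows that it is bounded. By Liouville's theorem it is constant, hence zero \cite{Ran}. All three $\Re D_a$ then vanish, and $D=0$ because $D_\pm$ is real on a half-line.
\end{proof}

To prove the first part of Theorem~\ref{thm}, take $G^X=S(X,0)$, which by (A2) is common to all limit points. Admissibility of differences and monotonicity follow from Proposition~\ref{two}, and continuity from \eqref{holder}.

For the divergence, \eqref{grad} gives $|S_\pm(X,0)-z_\pm X|\le C|X|$ for $|X|\ge1$ and all $\mu$. At $\mu=is$ with $s>0$, both gaps of the pair $(z_+,z_-)$ equal $\frac{\sqrt3}2s^{1/3}$. Hence $Y_\pm(X,0)/X\ge1$ at one fixed large $s$. This function is non-negative and harmonic in the upper half-plane, so by Harnack's inequality it is bounded away from zero at every non-real point, uniformly in $|X|\ge1$.

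Propositions~\ref{two} and \ref{comp}, with \eqref{asym}, now show that all limit points agree at every $P$. They also give the stated characterisation.

Finally, a pair is determined by the two distributions $\Delta Y_\pm$ and its behaviour at $i\infty$. Indeed, if $\Delta Y_\pm[D]=0$ on $\Omega_\pm$, then \eqref{gaps} shows that $\Re D_\pm$ is harmonic on $\C\setminus\{0\}$. It is bounded near $0$ and grows sublinearly, so it is constant. Thus $S(\cdot,0)$ is determined by the initial densities of states.

\subsection{Effective velocity}

By \eqref{grad} and \eqref{apriori}, the gradient of $S^\ve$ in $P$ is at most $(1+|\mu|^{2/3})$ times a function of $P$ which is bounded in $L^2_{\rm loc}$. This bound passes to the weak limit. So $S$ is an $H^1_{\rm loc}$ function of $P$ with values in the Hilbert space of couples of analytic functions that are square integrable against $(1+|\mu|)^{-4}$. Its derivatives are pairs at almost every $P$.

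Difference quotients in a fixed direction converge in $L^2_{\rm loc}$, hence almost everywhere along a subsequence. Each of them is admissible by Proposition~\ref{two}. Using rational directions and then continuity, we find that for almost every $P$
\begin{equation}\label{tangent}
\partial_XS\quad\text{and}\quad\partial_TS+c\,\partial_XS\quad\text{are admissible for all }c\in\R\;.
\end{equation}

At almost every $P$ we also have $\partial_XS_\pm-z_\pm\to0$ and $\partial_TS_\pm-\sqrt3z_\pm^2\to0$ as $\mu\to i\infty$. Indeed, by Lemma~\ref{large} and the mean value property, the suprema of these differences over $\mu\in i[2^l,2^{l+1}]$ are $O(2^{-l/3})$ in $L^1_{\rm loc}(\dd P)$, and this is summable in $l$.

Fix such a point and drop the sign. The function $g$ is non-negative and equal to $|g|$, so it is subharmonic and $\rho\ge0$. It is strictly positive off the real axis, being harmonic there and not identically zero. By \eqref{tangent}, $h-cg$ is a gap of an admissible pair for every $c$. Lemma~\ref{kato} then shows that $f$ is a measure and that
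\[
(h-cg)(f-c\rho)\ge0\qquad\text{for all }c\in\R\;.
\]
Let $\hat\rho,\hat f$ be the densities of $\rho,f$ with respect to $\rho+|f|$. Almost everywhere for that measure, the polynomial $(h-cg)(\hat f-c\hat\rho)$ is non-negative for all rational $c$. Its discriminant $(h\hat\rho-g\hat f)^2$ must therefore vanish. This proves $gf=h\rho$.

As $c\to+\infty$, the subharmonic functions $(\pm h-cg)\vee0$ decrease to zero off the real axis, hence locally uniformly. Thus $|h|\le cg+o(1)$, and $h=0$ wherever $g=0$. The continuity equation is immediate from \eqref{dos}.

It remains to see that the system is closed. The measures $\rho_\pm$ determine $\partial_XS(P)$, by the last paragraph of the previous subsection. Proposition~\ref{comp}, applied to the linear family $G^c=c\,\partial_XS(P)$, then shows that \eqref{tangent} and the behaviour at $i\infty$ determine $\partial_TS(P)$. This proves the second part of Theorem~\ref{thm}.

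\subsection{Averages of the field}

By Lemma~\ref{large}, for real $z\ge1$ the function $|m|^2$ differs from $6z(\partial_XS^\ve_+-z)$ by $O(1/z)$ in $L^1_{\rm loc}$, uniformly in $\ve$. Letting first $\ve\to0$ and then $z\to\infty$ shows that $|m|^2$ converges as a distribution. By \eqref{miura},
\[
u=\tfrac1{12}-\tfrac16|m|^2+\tfrac23\ve\,\partial_X\alpha\;,
\]
and the last term tends to zero as a distribution. This gives \eqref{ubar}.

By \eqref{apriori}, $w$ and $u^2$ are bounded in $L^\infty_TL^2_X$ and $L^\infty_TL_X^{3/2}$. Their weak limit points satisfy the two conservation laws obtained from \eqref{sys}. These laws fix their $X$-derivatives, and integrability in $X$ then fixes the limits themselves. The proof of Theorem~\ref{thm} is complete.

\subsection{Illustration: the soliton gas}

Write $\mu(k)=\prod_j(k-\kappa_j)$. A soliton with direction $\pm$ corresponds to the point $\mu(p)=\mu(q)$ of the half-line $\pm\mu>0$, in the range where the three vacuum exponents are real. We call this the soliton range and parametrise it by $\eta$. The rest of the half-line is the radiation band.

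\begin{corollary}\label{cor}
Take any sequence of $N$-soliton solutions satisfying \eqref{reg}, with $\ve=1/N$, and pass to a subsequence along which {\rm(A2)} holds. Then Theorem~\ref{thm} applies. With all measures restricted to the soliton range, for almost every $P$,
\begin{equation}\label{ndr}
\begin{aligned}
g_\pm(\eta)&=\eta+\int\varphi_{\rm O}(\eta,\eta')\,\rho_\pm(\dd\eta')+\int\varphi_{\rm H}(\eta,\eta')\,\rho_\mp(\dd\eta')\;,\\
h_\pm(\eta)&=\pm\eta\sqrt{1-\eta^2}+\int\varphi_{\rm O}(\eta,\eta')\,f_\pm(\dd\eta')+\int\varphi_{\rm H}(\eta,\eta')\,f_\mp(\dd\eta')\;,
\end{aligned}
\end{equation}
and $\bar u=\sum_\pm\int\eta\,\rho_\pm(\dd\eta)$.
\end{corollary}

With $g_\pm=\sigma_\pm\rho_\pm$ and $h_\pm=\sigma_\pm f_\pm$, these are the two sets of nonlinear dispersion relations of \cite{BD}. Substituting \eqref{ndr} into $g_\pm v_\pm^{\rm eff}=h_\pm$ gives their equation for the effective velocities.

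\begin{proof}
Assumption (A1) was checked in Section~\ref{sec:sol}. At the point $P/\ve$ write
\[
R(k)=\tau^{[k]}/\tau=\prod_i\frac{k-\gamma_i}{k-q_i}\;.
\]
For real $k\notin K_+\cup K_-$, all terms of $\tau^{[k]}$ are positive. For non-real $k$, all terms of $\tau^{[k,\bar k]}$ are positive, so $\Psi(k)\ne0$ by \eqref{fay}. Hence every $\gamma_i$ lies in $K_+\cup K_-$.

For non-real $\mu$, the functions $\Psi(k_a)$ are the first components of three solutions of \eqref{lax}. Their behaviour as $x\to\pm\infty$ shows that these solutions span the ranges of the $\Pi^a$. Their determinant is constant and has its vacuum value, independent of $N$. Since $\sum_a\Xi(k_a)=0$, \eqref{det} gives
\[
\prod_i\Big|\frac{\mu-\mu(\gamma_i)}{\mu-\mu(q_i)}\Big|=\prod_a|R(k_a)|\le e^{C\ve^{-1/2}}\;.
\]

Let $\varpi_P$ be a weak limit point of $\ve\sum_i(\delta_{\gamma_i}-\delta_{q_i})$. The image of $\varpi_P$ under $k\mapsto\mu(k)$ has zero mass and a non-positive logarithmic potential. This potential is harmonic outside an interval and vanishes at infinity, so the maximum principle makes it zero. The image measure is therefore zero.

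The only identification made by $k\mapsto\mu(k)$ on $K_+\cup K_-$ is that of $p$ with $q$. Hence $\varpi_P-\varpi_0=\sum_\pm\int(\delta_p-\delta_q)\,\nu_\pm(\dd\eta;P)$, for signed measures $\nu_\pm$ of bounded variation. It follows that
\begin{equation}\label{ssol}
\Re S_a(P;\mu)=k_a^{\rm R}X+\sqrt3\,\Re\big(k_a^2-\tfrac16\big)T+\sum_\pm\int\log\Big|\frac{k_a-p}{k_a-q}\Big|\,\nu_\pm(\dd\eta;P)\;,
\end{equation}
where $k_a^{\rm R}=\Re k_a$. For $a=\pm$ this uses \eqref{height} and \eqref{ratio}. It extends to $a=0$ because both sides add up to zero over $a$.

On the soliton range, \eqref{ssol} shows that $\Delta Y_\pm(P)=4\pi\nu_\pm$. So $\rho_\pm=\partial_X\nu_\pm$ and $f_\pm=-\partial_T\nu_\pm$. These are finite measures, because they vanish near $\mu=0$ and the band edge is an interior point of $\Omega_\pm$.

On the same range the two exponents entering $Y_\pm$ are $p$ and $q$. For these,
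\[
p-q=\eta\;,\qquad\sqrt3(p^2-q^2)=-\eta v\;,\qquad\log\Big|\frac{p-p'}{p-q'}\Big|-\log\Big|\frac{q-p'}{q-q'}\Big|=\varphi(\eta,\eta')\;.
\]
Differentiating \eqref{ssol} in $P$ for non-real $\mu$, and then averaging over small discs, gives \eqref{ndr}. The logarithmic singularities are integrable, since $\rho_\pm$ and $|f_\pm|$ are dominated by Laplacians of locally bounded subharmonic functions. The formula for $\bar u$ follows from \eqref{ubar} and \eqref{ssol}, using $k_+=z_++1/(12z_+)+O(z_+^{-2})$.
\end{proof}

\subsection{Illustration: random fields and radiation}

The theorem covers the partitioning protocol, without any assumption that the initial states are Gibbs states. Choose $X_0<\dots<X_n$. On each interval $[X_i/\ve,X_{i+1}/\ve]$ let $r(x,0)=\mathsf r_i(x-X_i/\ve)$, cut off smoothly over a unit length at both ends, and set $r=0$ elsewhere. Here the $\mathsf r_i$ are arbitrary smooth stationary ergodic fields with $\mathbb E\big(|\mathsf r_i|^6+|\partial_x\mathsf r_i|^3+|\partial_x^2\mathsf r_i|^2\big)<\infty$.

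Birkhoff's theorem gives (A1) almost surely. By the Furstenberg--Kesten theorem \cite{FK}, almost surely $\ve\log\|\M^{\pm1}\|$ converges from $X_i$ to each $X\in(X_i,X_{i+1})$, for all rational $\mu$. Outside these intervals the field is the vacuum. By \eqref{lyap} and continuity all limit points agree at $T=0$, so (A2) holds.

The class of limits is strictly larger than that of soliton gases. Every solution of Section~\ref{sec:sol} has $u\ge0$, because $\tau$ is a sum of exponentials with positive coefficients. By contrast, for a real Schwartz function $A$, the wave train $r(x,0)=A(\ve x)\cos x$ satisfies (A1) and has $\bar u(X,0)=-A(X)^2/6$. Regular soliton gases on a zero background are therefore not a complete description at the Euler scale. Equations \eqref{ghd}, posed on the two full half-lines, describe both kinds of state.

\section{Conclusion}\label{sec:concl}

We have derived the Euler-scale GHD of the good Boussinesq equation from the equation itself, for all data of Miura type with extensive energy and a macroscopic profile. The kinetic equations of \cite{BD} follow as the special case of $N$-soliton solutions, at any density and for any positions. The overtaking and head-on shifts are not inputs of the argument. Both come from the two combinations of Lyapunov exponents in \eqref{gaps}.

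The result has limits. It gives no rate of convergence and no individual trajectories, both of which are obtained for the dilute Toda lattice in \cite{AN}. Uniqueness is proved under the two-point condition, which acts as an entropy condition, and not among all weak solutions of \eqref{ghd}. We have not treated the single soliton with $\eta>\sqrt3/2$ that \cite{BD} also allows, nor resonances, nor the ``bad'' equation. The thermodynamic predictions of \cite{BD}, namely the free energy and the correlation functions, are not addressed.

The comparison principle uses little that is specific to \eqref{bou}. An extension to the higher Gelfand--Dickey reductions of KP would require an analogue of Lemma~\ref{cone} for the intermediate exterior powers of the Lax system.

\appendix

\section{The energy estimate}\label{app:A}

We prove Proposition~\ref{energy}. The equation reads $r_t=-ir_{xx}-2i\bar Q\,\bar r_x$. The first term is skew-adjoint. In the second, an antilinear map of $\C=\R^2$ is a symmetric matrix. The energy method for symmetric hyperbolic systems \cite{Kato} thus gives a unique local solution in every $H^s$ with $s\ge2$. It persists while $\|r_x\|_{L^\infty}$ stays bounded, and weighted energy estimates preserve the Schwartz class. It suffices to bound $\E$, which controls the $H^2$ norm. (For $Q_\infty=0$, global well-posedness in $L^2$ is due to Gr\"unrock \cite{Gru}.)

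The integrals of $r$, $|r|^2$, $u$ and $w$ are conserved, as is $H=\int\big[\frac12(u^2+w^2+u_x^2)-2u^3\big]$. Put $U=3u-\frac14$ and $V=3w-2\sqrt3\lambda_*$. Up to multiples of $\int u$ and $\int w$, the quantity $\frac92H$ is the integral of $e=\frac14\big(V^2+U_x^2-\frac43U^3\big)$ minus its vacuum value. By \eqref{miura},
\[
e=\big(\beta_{xx}-\beta\alpha_x-3\alpha\beta_x+\tfrac23\Im Q^3\big)^2+(\alpha_{xx}-\alpha\alpha_x-\beta\beta_x)^2-\tfrac13\big(2\alpha_x-|Q|^2\big)^3\;.
\]
Modulo total derivatives, its terms of degree three, four and five are
\[
5\alpha_x\beta_x^2-\tfrac53\alpha_x^3\;,\qquad5|Q|^2|Q_x|^2\;,\qquad\big(10\alpha^2\beta^2-\tfrac53\beta^4\big)\alpha_x\;.
\]
After one more integration by parts, $e$ is equivalent to
\[
\tilde e(Q)=|Q_{xx}|^2+\tfrac{10}3\Re(QQ_xQ_{xx})+5|Q|^2|Q_x|^2-\tfrac56\Re(Q^4\bar Q_x)+\tfrac13|Q|^6+\tfrac49(\Im Q^3)^2\;.
\]
With $s_1=|Q_{xx}|$, $s_2=|Q||Q_x|$ and $s_3=|Q|^3$,
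\[
\tilde e(Q)\ge\big(s_1-\tfrac53s_2\big)^2+\tfrac{20}9s_2^2-\tfrac56s_2s_3+\tfrac13s_3^2\ge c\,(s_1^2+s_2^2+s_3^2)
\]
for some $c>0$, because $25/36<80/27$.

Now substitute $Q=Q_\infty+r$. The difference $\tilde e(Q)-\tilde e(Q_\infty)-\tilde e(r)$ consists of total derivatives, a term linear in $r$, and a remainder. The linear term has a conserved integral. For any $\delta>0$, the remainder is bounded by
\[
\delta\big(|r|^2|r_x|^2+|r|^6\big)+C_\delta\big(|r|^2+|r_x|^2\big)\;.
\]
Using $\|r_x\|_{L^2}^2\le\|r\|_{L^2}\|r_{xx}\|_{L^2}$, we obtain a conserved quantity $\tilde H$ with $c\,\E-C\int|r|^2\le\tilde H\le C\E$. Adding a large multiple of $\int|r|^2$ gives a conserved quantity comparable to $\E$. \qed

\section{A lemma of potential theory}\label{app:B}

The following is a variant of Kato's inequality (compare \cite{BP}). A \emph{test function} is a bounded, non-negative $H^1$ function with compact support in the slit plane $\Omega$ under consideration.

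\begin{lemma}\label{kato}
{\rm(a)} Let $W\in H^1_{\rm loc}(\Omega)$ be locally bounded. Suppose that $\int\nabla W\cdot\nabla\chi\le0$ for every $\delta>0$ and every test function $\chi$ vanishing where $W\le\delta$. Then $W\vee0$ is subharmonic.

{\rm(b)} Let $F$ be a gap of an admissible pair. Then $F\in H^1_{\rm loc}(\Omega)$, both $F\vee0$ and $(-F)\vee0$ are subharmonic, $\Delta F$ is a measure, and $F\Delta F\ge0$.
\end{lemma}

\begin{proof}
(a) Let $\Theta$ be zero below $\delta$, one above $2\delta$, and linear in between. For a smooth test function $\chi_0$, the choice $\chi=\chi_0\Theta(W)$ gives
\[
\int\Theta(W)\,\nabla W\cdot\nabla\chi_0\le-\int\chi_0\,\Theta'(W)|\nabla W|^2\le0\;.
\]
Letting $\delta\to0$ yields $\int\nabla(W\vee0)\cdot\nabla\chi_0\le0$.

(b) A locally bounded subharmonic function belongs to $H^1_{\rm loc}$, by Caccioppoli's inequality. Off the real axis $F$ is smooth and $|\nabla F|=|\nabla|F||$ almost everywhere. Since $F$ is even under $\mu\to\bar\mu$, it belongs to $H^1_{\rm loc}(\Omega)$.

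Where $\pm F>\delta$ we have $\pm F=|F|$, so (a) applies to $W=\pm F$. Thus $F$ is a difference of locally bounded subharmonic functions, and $\Delta F$ is a measure. Its radial mollifications converge to it in $H^1_{\rm loc}$, and boundedly at every point. For a smooth test function $\chi$ this justifies
\[
\int\chi F\,\dd(\Delta F)=-\int\nabla(\chi F)\cdot\nabla F=-\int\nabla(\chi|F|)\cdot\nabla|F|\ge0\;.\qedhere
\]
\end{proof}

\end{document}
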